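\documentclass[11pt,a4paper]{amsart}
\usepackage[width=16cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amssymb,mathrsfs,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\VV}{\mathscr{C}}
\newcommand{\XX}{\mathscr{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title{A variational method for subcritical $\Phi^4$ in infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
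We prove that the free energy of the $\Phi^4$ model with covariance $(1-\Delta)^{-s}$ converges when the ultraviolet and volume cutoffs are removed together. The limit is the minimum of a translation invariant stochastic control problem on $\R^d$ which contains no cutoff. This holds for $d\le4$, in the whole subcritical range $s>d/4$, at every coupling, and for nonlinear functionals of the empirical field. It extends the theorem of Barashkov and Gubinelli, which concerns $d=3$, $s=1$ and a fixed torus, and it yields a Gibbs variational principle and a process level large deviation principle. The main tool is an approximate solution of the Polchinski equation whose error is bounded below for all fields.
\end{abstract}

\keywords{Euclidean quantum field theory, Bou\'e--Dupuis formula, Polchinski equation, thermodynamic limit, large deviations.}

\maketitle

\section{Introduction}

Let $1\le d\le4$, $s>d/4$ and $\lambda>0$. Let $\vartheta_L$ be the centered Gaussian measure with covariance $(1-\Delta)^{-s}$ on the torus $\Lambda=\Lambda_L=\R^d/L\mathbb{Z}^d$, $L\ge1$. Fix a real even Schwartz function $\rho$ of integral one and put $\rho_T=T^d\rho(T\cdot)$ for $T\ge1$. The regularized $\Phi^4$ measure and its free energy are
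\begin{gather*}
\nu_{T,L}(\dd\phi)\propto e^{-V_T(\rho_T*\phi)}\vartheta_L(\dd\phi),\qquad V_T(\varphi)=\lambda\int_\Lambda(\varphi^4-a_T\varphi^2-b_T)\,\dd x,\\
\cW_{T,L}(f)=-\frac1{|\Lambda|}\log\int\exp\big[-|\Lambda|f(\phi)-V_T(\rho_T*\phi)\big]\,\vartheta_L(\dd\phi).
\end{gather*}
The condition $s>d/4$ says that the model is subcritical. The number of divergent terms in the constants $a_T,b_T$ tends to infinity as $s\downarrow d/4$.

For $d=3$, $s=1$ and fixed $L$, Barashkov and Gubinelli \cite{BG} proved that $\cW_{T,L}(f)$ converges as $T\to\infty$ for continuous $f$ of linear growth. They identified the limit as the value of a control problem without ultraviolet cutoff, and left the limit $L\to\infty$ open. Our purpose is to take this limit, at every coupling and in the whole subcritical range.

Fix $\beta>\max(0,d/2-s)$. Let $\XX$ be the closure of the smooth functions in the local H\"older--Besov space $\VV^{-\beta}_{\rm loc}(\R^d)$, and let $\cP$ be the set of translation invariant probability measures on $\XX$ with the weak topology. The empirical field of a periodic $\phi$ is
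\[
\cE_L(\phi)=\frac1{|\Lambda|}\int_\Lambda\delta_{\phi(\cdot+x)}\,\dd x\in\cP .
\]
An \emph{observable} is a function $f(\mu)=G(\mu)+\int F\dd\mu$, where $G\in C_b(\cP)$, $F\in C(\XX)$ and $|F(\phi)|\le C(1+\|\theta\phi\|^p_{\VV^{-\beta}})$ for some $\theta\in C_c^\infty$ and $p<2$. When $G=0$ we write $F$ for $f$.

The control problem is as follows. We use a decomposition into scales $(1-\Delta)^{-s}=\int_0^\infty J_t^2\dd t$. A \emph{stationary control} is an adapted drift $u$, together with a cylindrical Brownian motion $X$ on $L^2(\R^d)$, such that the law of $(X,u)$ is translation invariant. It is \emph{Brownian} if $u$ is a nonanticipative function of $X$ which commutes with translations. Its field and its cost are
\begin{equation}\label{eq:cost}
\phi_t=\int_0^tJ_r(\dd X_r+u_r\dd r),\qquad
\cC(u)=\E\int_0^\infty\!\!\int_{[0,1]^d}\Big[h_t(\phi_t)+\frac12\big(u_t+g_t(\phi_t)\big)^2\Big]\dd x\,\dd t .
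\end{equation}
The maps $h_t,g_t$ are deterministic, have range $O(1/t)$ and do not depend on $\rho$. They are given in Section~\ref{sec:large} by explicit formulas involving finitely many orders of perturbation theory. If $\cC(u)<\infty$, then $\phi_t$ has a limit $\phi_\infty$ in $\XX$, whose law we denote by $\mu_u$.

\begin{theorem}\label{th:main}
Let $d\le4$ and $s>d/4$. There are constants $a_T,b_T$, polynomial in $\lambda$ and independent of $L$, with the following properties.
\begin{enumerate}[(i)]
\item For every $\lambda>0$ and every observable $f$,
\[
\cW(f):=\lim_{T,L\to\infty}\cW_{T,L}(f\circ\cE_L)=\min_u\big\{f(\mu_u)+\cC(u)\big\}.
\]
No relation between $T$ and $L$ is required. The minimum runs over stationary controls of finite cost. The infimum over Brownian controls has the same value.
\item For every $\lambda>0$ the family $(\nu_{T,L})$ is tight on $\XX$. Each limit point as $T,L\to\infty$ equals $\mu_u$ for some minimizer $u$ of $\cC$.
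\item If $\lambda$ is small, all minimizers of $\cC$ have the same terminal law. The control problem then determines the infinite volume measure.
\end{enumerate}
\end{theorem}

Put $\cI(\mu)=\inf\{\cC(u):\mu_u=\mu\}$. This is a renormalized version of the sum of the energy density and the relative entropy density of $\mu$.

\begin{corollary}\label{cor:ldp}
For every $\lambda>0$, the law of $\cE_L$ under $\nu_{T,L}$ satisfies as $T,L\to\infty$ a large deviation principle on $\cP$ with speed $L^d$ and rate function $\cI-\cW(0)$. The function $\cI$ has compact sublevel sets, is affine and rotation invariant, and
\[
\cW(F)=\min_{\mu\in\cP}\Big\{\int F\dd\mu+\cI(\mu)\Big\},\qquad
\cI(\mu)=\sup_{F\in C_b(\XX)}\Big\{\cW(F)-\int F\dd\mu\Big\}.
\]
\end{corollary}

On the way we extend the fixed volume formula of \cite{BG} to all subcritical exponents. Here $\cC_{\infty,L}$ is the periodic version of \eqref{eq:cost}, see \eqref{eq:costTL}.

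\begin{theorem}\label{th:torus}
Let $d\le4$, $s>d/4$, $\lambda>0$ and $L<\infty$. Let $f$ be continuous on $\VV^{-\beta}(\Lambda)$, with $|f(\phi)|\le C(1+\|\phi\|_{\VV^{-\beta}}^p)$ for some $p<2$. Then
\[
\cW_{\infty,L}(f):=\lim_{T\to\infty}\cW_{T,L}(f)=\inf_u\big\{\E f(\phi_\infty)+\cC_{\infty,L}(u)\big\},
\]
where $u$ runs over the drifts of finite cost adapted to a cylindrical Brownian motion on $L^2(\Lambda)$.
\end{theorem}

Growth of order $p>2$ cannot be allowed: if $\hat\rho$ has compact support, the high modes of $\nu_{T,L}$ are Gaussian. Any finite mass term can be added to $V_T$ (Remark~\ref{rem:mass}). Since $\Phi^4_3$ has a phase transition (see \cite{CGW}), part (iii) cannot be expected for all values of the parameters. For large $\lambda$ we neither describe the set of minimizers nor prove that $\nu_{T,L}$ converges as $L\to\infty$.

The proof rests on a treatment of large fields. We solve Polchinski's equation \cite{Pol} to a high order in $\lambda$. We then flatten the resulting potential above the height $M_t\asymp t^{d/4}$, where the interaction of a cube of side $1/t$ becomes of order one. Since $M_t$ increases, the derivative in $t$ of the flattened quartic term is positive, and it dominates the errors which the flattening creates. So the running cost $h_t$ is bounded below by an integrable function of $t$, at every point and for every field. This makes the cost per unit volume lower semicontinuous. The cost is not continuous in the energy norm of the drift, and the opposite inequality requires a separate approximation argument.

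Let us recall the closest earlier work. In infinite volume the variational method has been developed in two dimensions: for polynomial and exponential interactions by Barashkov and Gubinelli \cite{BG3}, and for the sine-Gordon model at small coupling by Gubinelli and Meyer \cite{GM}. These papers study local perturbations of a given state, whereas we perturb by spatial averages. We know of no infinite volume variational formula for $\Phi^4_3$, at any coupling. The Gibbs variational principle for $P(\phi)_2$ is due to Guerra, Rosen and Simon \cite{GRS}, and lattice analogues of Corollary~\ref{cor:ldp} are in \cite{FO,Olla}. In the full subcritical range, Duch, Gubinelli and Rinaldi \cite{DGR} constructed fractional $\Phi^4_3$ measures as limit points by stochastic quantization. For the weakly coupled $\Phi^4_3$ measure in infinite volume see \cite{FeO,MS,DHYZ}, and for a fractional model in the plane see \cite{DG}. The point of (iii) is the variational characterization.

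Several ingredients come from elsewhere. The use of the error of an approximate effective potential as a running cost is taken from \cite{GM} and from Meyer \cite{Mey}; see also the drift measure of \cite{BG2}. In \cite{Mey}, large fields are identified as the obstacle to reaching the full subcritical range for sine-Gordon in this way. Our perturbative bounds are of the standard flow equation type \cite{Pol,Duch}. That the positivity of the quartic term should control large fields goes back to \cite{GJ,Ben}. The decomposition into scales is that of Bauerschmidt \cite{Bau}. Stationary drifts were related to entropy densities by F\"ollmer and Wakolbinger \cite{FW}. The relaxation to laws of controls, and the use of conditional expectations to preserve an $L^4$ bound, follow \cite{BG}.

Section~\ref{sec:control} sets up the control problem and states the properties of $h_t$ and $g_t$. Section~\ref{sec:bounds} contains the uniform bounds, and Section~\ref{sec:finite} proves Theorem~\ref{th:torus}. Parts (i) and (ii) of Theorem~\ref{th:main} and the corollary are proved in Section~\ref{sec:gamma}, and part (iii) in Section~\ref{sec:small}. The construction of $h_t$ and $g_t$ is postponed to Sections~\ref{sec:pert} and~\ref{sec:large}, which use only Lemma~\ref{lem:J}.

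\medskip
\textbf{Conventions.}
Fix an irrational $\delta$ with $\max(0,d/4-\beta)<\delta<\min(s-d/4,d/4)$, an integer $N$ with $2\delta N\ge d+1$, and set
\[
\alpha=d/4-\delta\in(0,\beta),\qquad\sigma=d/4+\delta<s,\qquad m=d+1,\qquad\tau=\tau_t=1+t.
\]
We allow $T=\infty$, with $\rho_\infty$ the Dirac mass $\Id$, and $L=\infty$, with $\Lambda_\infty=\R^d$. Functions on a torus are identified with periodic functions, and convolution operators with their kernels. We take $\VV^{-\beta}(\Lambda)$ to be the closure of the smooth functions, and $\Delta_i$ denotes the Littlewood--Paley blocks. For a measure, respectively a function, $k$ let
\[
\|k\|_t=\int(1+\tau|x|)^m|k|(\dd x),\qquad\|k\|_{t,\infty}=\sup_x(1+\tau|x|)^m|k(x)|,
\]
and let $|k|_1$ be the total variation. Let $\varpi=c\langle x\rangle^{-m}$ have integral one. Convolution with $k$ has norm $\lesssim\|k\|_0$ on $L^1(\varpi)$ and on $L^2(\varpi)$. For random fields we write
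\[
\EE v=\E\int v\,\varpi\,\dd x,\qquad\|w\|_\cH^2=\int_0^\infty\EE w_t^2\,\dd t .
\]
If $v$ is stationary, $\EE v$ is its mean per unit volume. The norm of $L^p(\mathbb P)$ is $\|\cdot\|_p$. Unless indicated, constants do not depend on $t,T,L$ or on the control.

\section{A stochastic control problem}\label{sec:control}

Take a real, even, nonzero $\eta_0\in C_c^\infty(-1,1)$. Let $\eta(r)=cr^{2m}\hat\eta_0(r)$, with $c$ such that $\int_0^\infty r^{2s-1}\eta(r)^2\dd r=1$. Define
\[
J_t=t^{-s-1/2}\eta(\langle D\rangle/t),\qquad J^T_t=\rho_T*J_t,\qquad\Sigma_t=J^T_t*J^T_t,\qquad\Sigma_t^L=\sum_{z\in\mathbb Z^d}\Sigma_t(\cdot+Lz),
\]
and $\Sigma^\infty_t=\Sigma_t$. Then $\int_0^\infty J_t^2\dd t=(1-\Delta)^{-s}$.

\begin{lemma}\label{lem:J}
The map $t\mapsto J_t$ is smooth from $[0,\infty)$ to the Schwartz space, and $J_t$ is supported in $\{|x|\le1/t\}$. For $n\le2$, $p\in\{1,2\}$ and $\gamma\in[0,2]$,
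\begin{align}
\|\nabla^nJ^T_t\|_t+\tau^{-d}\|\nabla^nJ^T_t\|_{t,\infty}&\lesssim\tau^{n-\sigma-1/2}(1\wedge T/\tau)^m,\label{eq:J}\\
\|\langle\cdot\rangle^m\Delta_iJ_t\|_{L^p}&\lesssim\tau^{d(1-1/p)-\sigma-1/2}(2^i/\tau)^\gamma.\label{eq:JLP}
\end{align}
In particular $\|\Sigma_t\|_t\lesssim\tau^{-2\sigma-1}$ and $\|\Sigma_t\|_{t,\infty}+\|\Sigma^L_t\|_{L^\infty}\lesssim\tau^{2\alpha-1}$.
\end{lemma}

\begin{proof}
The operator $J_t$ is a superposition of the Klein--Gordon propagators $\cos(r\langle D\rangle)$ with $|r|\le1/t$, which gives the support. For $t\le1$ the other claims follow from the rapid decay of $\eta$. For $t\ge1$, since $\eta$ is even, $J_t=t^{d-s-1/2}j_t(t\cdot)$ with $j_t$ bounded in the Schwartz space. This gives \eqref{eq:JLP} for $\gamma=0$, and \eqref{eq:J} for $\tau\le T$, where $\|\rho_T\|_t\lesssim1$. For $k\le m$ we can also write $J_t=t^{-2k}(1-\Delta)^k\tilde J_t$, with $\tilde J_t$ of the same form. Moving $(1-\Delta)^m$ onto $\rho_T$ gives \eqref{eq:J} for $\tau>T$, because then $\|(1-\Delta)^m\rho_T\|_t\lesssim T^m\tau^m$. Moving $1-\Delta$ onto $\Delta_i$ gives \eqref{eq:JLP} for $\gamma=2$, and hence for $\gamma\in[0,2]$.
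\end{proof}

\begin{definition}
A control on $\Lambda_L$, $L\le\infty$, consists of a filtered probability space, a cylindrical $(\cF_t)$-Brownian motion $X$ on $L^2(\Lambda_L)$, and a progressively measurable field $u$ on $\Lambda_L$ with $\int_0^S\EE u_t^2\dd t<\infty$ for all $S<\infty$. We put
\[
W_t=\int_0^tJ_r\dd X_r,\qquad I_t(u)=\int_0^tJ_ru_r\dd r,\qquad\phi_t=W_t+I_t(u).
\]
\end{definition}

Stationary and Brownian controls are defined as in the introduction. A stationary control can be realized on the path space of $(X,\int_0^\cdot u)$. There translations preserve the measure and each $\cF_t$, so they commute with conditional expectations. A control on a torus becomes stationary after an independent uniform translation, which we include in $\cF_0$.

We use the Bou\'e--Dupuis formula in the following form \cite{BD,Leh,Ust}.

\begin{theorem}\label{th:BD}
Let $L<\infty$, and let $\Psi(X)$ and $e^{-\Psi(X)}$ be square integrable. For a control $l$ with $\|l\|_\cH<\infty$, the number
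\[
\E\Big[\Psi\Big(X+\int_0^\cdot l\Big)+\frac12\int_0^\infty\|l_t\|^2_{L^2(\Lambda)}\dd t\Big]+\log\E e^{-\Psi(X)}
\]
is at least the relative entropy of the law of $X+\int_0^\cdot l$ with respect to the probability measure proportional to $e^{-\Psi}\,\mathrm{Law}(X)$. Its infimum over drifts adapted to $X$ is zero.
\end{theorem}

The inequality is F\"ollmer's entropy bound. For the last claim one approximates the density in $L^2$ by smooth cylindrical densities bounded away from zero, whose F\"ollmer drifts are Lipschitz; see \cite{Leh}.

We now describe the running cost. Let $\chi$ be smooth and odd, with $\chi(y)=y$ on $[-1,1]$, $|\chi(y)|\le|y|$, and $\chi'$ compactly supported. With a constant $\varepsilon>0$ fixed below, put
\begin{gather*}
M_t=\varepsilon\tau^{d/4},\qquad\chi_t(\varphi)=M_t\,\chi(\varphi/M_t),\qquad q(y)=\frac{y^4}{(1+y^{2N})^{1/N}},\\
\omega(y)=4q(y)-yq'(y)=\frac{2y^{2N+4}}{(1+y^{2N})^{1+1/N}}\asymp\min(y^{2N+4},y^2).
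\end{gather*}
The function $M_t^4q(z/M_t)$ increases to $z^4$ as $t\to\infty$, and
\begin{equation}\label{eq:gain}
\partial_t\big[M_t^4q(z/M_t)\big]=\tfrac d4\varepsilon^4\tau^{d-1}\omega(z/M_t).
\end{equation}
For a functional $U_t$ of periodic fields, the error in the Polchinski equation is
\[
\mathsf H_t[U]=\partial_tU_t+\tfrac12\mathrm{Tr}_{L^2(\Lambda)}(\Sigma_t\nabla^2U_t)-\tfrac12\|J^T_t\nabla U_t\|^2_{L^2(\Lambda)} .
\]

\begin{proposition}\label{prop:key}
There are $a_T,b_T$, polynomial in $\lambda$ and independent of $L$, for which the following holds. Given $\bar\lambda$, one can choose $\varepsilon$ so that for all $\lambda\le\bar\lambda$ and $T,L\in[1,\infty]$ there are maps $g_t=g_t^T:L^2(\varpi)\to L^2(\varpi)$ and $h_t=h_t^{T,L}:L^2(\varpi)\to L^1(\varpi)$, commuting with translations, with the properties below. The constants do not depend on $\lambda\le\bar\lambda$, and $\pi_t$ is a probability measure with $\|\pi_t\|_t\lesssim1$.
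\begin{enumerate}[(a)]
\item For $T,L<\infty$ there is a functional $U_t$ on $H^5(\Lambda)$, smooth in the field and continuous and piecewise $C^1$ in $t$, such that
\[
U_0(0)=0,\qquad J^T_t\nabla U_t=g_t,\qquad\mathsf H_t[U]=\int_\Lambda h_t\,\dd x .
\]
As $t\to\infty$, $U_t\to V_T$ uniformly on bounded sets, and $\liminf_t\inf_\varphi U_t(\varphi)>-\infty$.
\item For some $c>0$ and all $\varphi$, almost everywhere in space,
\[
c\lambda\tau^{d-1}\omega(\varphi/M_t)-C\lambda\tau^{-2}\le h_t(\varphi)\le C\lambda\tau^{d-1}\pi_t*\omega(\varphi/M_t)+C\lambda\tau^{-2}.
\]
\item $g_t(0)=0$ and $|g_t(\varphi)-g_t(\varphi')|\le C\lambda\tau^{\alpha-1/2}\pi_t*|\varphi-\varphi'|$.
\item Let $T_j\to\infty$, let $L_j=L$ or $L_j\to L=\infty$, and let $\varphi_j\to\varphi$ in $L^2(\varpi)$. Then $g_t^{T_j}(\varphi_j)\to g_t^\infty(\varphi)$ in $L^2(\varpi)$ and $h_t^{T_j,L_j}(\varphi_j)\to h_t^{\infty,L}(\varphi)$ in $L^1(\varpi)$.
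\item For $T=\infty$ the maps do not depend on $\rho$, and their values at $x$ depend only on the field within distance $C/t$ of $x$. For $T=L=\infty$ they commute with rotations.
\end{enumerate}
\end{proposition}

For a control on a torus we define
\begin{equation}\label{eq:costTL}
l_t=u_t+g_t(\rho_T*\phi_t),\qquad
\cC_{T,L}(u)=\E\int_0^\infty\frac1{|\Lambda|}\int_\Lambda\Big[h_t(\rho_T*\phi_t)+\frac12l_t^2\Big]\dd x\,\dd t .
\end{equation}
By (b) this is well defined in $[-C,\infty]$, and it is unchanged by a random translation. For stationary controls it equals $\int_0^\infty\EE[h_t(\rho_T*\phi_t)+l_t^2/2]\dd t$. We take this as the definition when $L=\infty$. The cost in \eqref{eq:cost} is $\cC=\cC_{\infty,\infty}$.

\section{Bounds}\label{sec:bounds}

Call a drift $v$ \emph{moderate} if $\|v_t(x)\|_p\lesssim\sqrt p\,\tau^{(d-1)/2}$ for all $p\ge2$, uniformly in $t$ and $x$.

\begin{lemma}\label{lem:moderate}
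Let $\gamma>\alpha$ and $\theta\in C_c^\infty$. There is $\kappa>0$ such that the following holds.
\begin{enumerate}[(i)]
\item If $v$ is moderate, then $Y=W+I(v)$ has a limit $Y_\infty$, and for $p\ge2$
\begin{gather*}
\|Y_t(x)\|_p\lesssim\sqrt p\,\tau^\alpha,\qquad
\big\|\,\|\theta(Y_\infty-Y_t)\|_{\VV^{-\gamma}}\big\|_p\lesssim\sqrt p\,\tau^{-\kappa},\\
\|\omega(\rho_T*Y_t(x)/M_t)\|_p\lesssim_p\tau^{-d-1},\qquad\|h_t(\rho_T*Y_t)(x)\|_p\lesssim_p\lambda\tau^{-2}.
\end{gather*}
\item If $w$ is stationary and $\|w\|_\cH<\infty$, then
\[
\EE|I_\infty(w)-I_t(w)|^2\lesssim\tau^{-2\sigma}\|w\|_\cH^2,\qquad
\E\|\theta(I_\infty(w)-I_t(w))\|^2_{\VV^{-\gamma}}\lesssim\tau^{-2\kappa}\|w\|_\cH^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\alpha<\gamma'<\min(\gamma,2)$ and let $\kappa=\gamma'-\alpha$. We have $\E W_t(x)^2\lesssim\tau^{2\alpha}$ and $\|J_tv_t(x)\|_p\lesssim\sqrt p\,\tau^{\alpha-1}$, which gives the first bound. Since $\omega(y)\le2y^{2N+4}$ and $\tau^\alpha/M_t\lesssim\tau^{-\delta}$, the third bound follows, and the fourth follows by Proposition~\ref{prop:key}(b). In the same way \eqref{eq:JLP} gives
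\[
\|\Delta_i(Y_{t'}-Y_t)(x)\|_p\lesssim\sqrt p\,2^{i\gamma'}\tau^{-\kappa},\qquad t'\ge t.
\]
Choose $p_0,\gamma''$ with $\gamma'<\gamma''<\gamma-d/p_0$. For $p\ge p_0$, Minkowski's inequality gives the second bound in the weighted space $B^{-\gamma''}_{p_0,p_0}(\varpi)$, which embeds in $\VV^{-\gamma}_{\rm loc}$.

For (ii), stationarity gives $\EE|J_tw_t|^2\lesssim\tau^{-2\sigma-1}\EE w_t^2$, and \eqref{eq:JLP} gives
\[
|\Delta_iJ_tw_t(x)|\lesssim2^{i\gamma'}\tau^{-1/2-\kappa}\langle x\rangle^m\|w_t\|_{L^2(\varpi)}.
\]
Both claims follow from the Cauchy--Schwarz inequality in $t$.
\end{proof}

The \emph{reduced drift} of a control is $w_t=u_t+g_t(\chi_t(\rho_T*\phi_t))$. Conversely $w$ determines $u$, since
\begin{equation}\label{eq:ode}
\phi_t=W_t+I_t(w)-\int_0^tJ_r\,g_r(\chi_r(\rho_T*\phi_r))\,\dd r
\end{equation}
is a Lipschitz equation in $L^2(\varpi)$. This correspondence preserves stationarity and the Brownian property. By Proposition~\ref{prop:key}(c) and $|y-\chi(y)|^2\lesssim\omega(y)$,
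\begin{equation}\label{eq:gsplit}
|g_t(\chi_t(\varphi))|\lesssim\tau^{(d-1)/2},\qquad|g_t(\varphi)-g_t(\chi_t(\varphi))|^2\lesssim\tau^{d-1}\pi_t*\omega(\varphi/M_t).
\end{equation}
Hence $\phi=Y+I(w)$ with $Y$ as in Lemma~\ref{lem:moderate}(i). When $\|w\|_\cH<\infty$ we put $Z=\rho_T*I_\infty(w)$. The next lemma recovers the two coercive terms of \cite{BG}.

\begin{lemma}\label{lem:coercive}
A stationary control has finite cost if and only if $\|w\|_\cH$ and $\EE Z^4$ are finite. In that case
\begin{gather}
c\big(\|w\|_\cH^2+\EE Z^4\big)-C\le\cC_{T,L}(u)\le C\big(1+\|w\|_\cH^2+\EE Z^4\big),\label{eq:coercive}\\
\E\|\theta(\phi_\infty-\phi_t)\|_{\VV^{-\gamma}}^2\lesssim\tau^{-2\kappa}(1+\|w\|_\cH^2),\qquad\gamma>\alpha,\label{eq:terminal}\\
\int_S^\infty\EE\big[|h_t(\rho_T*\phi_t)|+|l_t-w_t|^2\big]\dd t\lesssim\tau_S^{-\delta}(1+\|w\|^2_\cH)+\EE\big[Z^4(1\wedge|Z|/M_S)\big].\label{eq:tail}
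\end{gather}
\end{lemma}

\begin{proof}
Let $\Omega_t=\tau^{d-1}\EE\,\omega(\rho_T*\phi_t/M_t)$. By Proposition~\ref{prop:key}(b) and \eqref{eq:gsplit},
\[
\cC_{T,L}(u)\ge c\int_0^\infty\Omega_t\dd t+\tfrac12\|l\|_\cH^2-C,\qquad
\EE\big[|h_t(\rho_T*\phi_t)|+|l_t-w_t|^2\big]\lesssim\tau^{-2}+\Omega_t .
\]
So the cost controls $\|w\|_\cH^2$. Assume from now on that $\|w\|_\cH<\infty$. Then \eqref{eq:terminal} follows from Lemma~\ref{lem:moderate}. Let $\Omega'_t=\tau^{d-1}\EE\,\omega(Z/M_t)$ and write
\[
\rho_T*\phi_t-Z=\rho_T*Y_t+\rho_T*(I_t(w)-I_\infty(w)).
\]
We use $\omega(a+b)\lesssim\omega(a)+\omega(b)$, $\omega(y)\le2y^2$ and Lemma~\ref{lem:moderate}. Since $\tau^{d-1}M_t^{-2}\tau^{-2\sigma}\lesssim\tau^{-1-2\delta}$, each of $\Omega_t,\Omega'_t$ is bounded by a constant times the other plus $C(\tau^{-2}+\tau^{-1-2\delta}\|w\|_\cH^2)$. By \eqref{eq:gain},
\[
\tfrac d4\varepsilon^4\int_S^\infty\Omega'_t\dd t=\EE\big[Z^4-M_S^4q(Z/M_S)\big].
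\]
The bracket lies between $Z^4-M_S^2Z^2$ and $Z^4(1\wedge|Z|/M_S)$, and $\EE Z^2\lesssim\|w\|_\cH^2$. This proves \eqref{eq:tail} and, with $S=0$, the remaining claims.
\end{proof}

Fix $\gamma\in(\alpha,\beta)$. Bounded subsets of $\VV^{-\gamma}_{\rm loc}$ are relatively compact in $\XX$. So \eqref{eq:terminal} at $t=0$ shows that the terminal laws of stationary controls of bounded cost are tight, and that every observable $F$ is uniformly integrable under them. Since $F$ grows less than quadratically, it also gives
\begin{equation}\label{eq:Fsmall}
\int|F|\dd\mu_u\le\tfrac12\cC_{T,L}(u)+C_F .
\end{equation}

\section{Finite volume}\label{sec:finite}

The following statement contains Theorem~\ref{th:torus}. It holds for every $\beta>\alpha$.

\begin{proposition}\label{prop:torus}
Let $L<\infty$ and let $f$ be as in Theorem~\ref{th:torus}. As $T\to\infty$, $\cW_{T,L}(f)$ converges and $\nu_{T,L}$ converges weakly to a measure $\nu_{\infty,L}$. For all $T\le\infty$,
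\begin{equation}\label{eq:torus}
\cW_{T,L}(f)=\inf_u\big\{\E f(\phi_\infty)+\cC_{T,L}(u)\big\}.
\end{equation}
The infimum may be taken over all controls of finite cost, or over those adapted to $X$. If $f=0$, the terminal laws of any minimizing sequence converge to $\nu_{T,L}$ in total variation.
\end{proposition}

\begin{proof}
\textbf{Step 1.} Let $Y=Y^T$ solve
\begin{equation}\label{eq:free}
Y_t=W_t-\int_0^tJ_r\,g_r(\rho_T*Y_r)\dd r,
\end{equation}
and put $\Psi^T=\int_0^\infty\int_\Lambda h_t(\rho_T*Y_t)\dd x\,\dd t$. By Proposition~\ref{prop:key}(c), $n(t)=\sup_x\|Y_t(x)\|_p$ satisfies
\begin{equation}\label{eq:gronwall}
n(t)\lesssim\sqrt p\,\tau^\alpha+\int_0^t\tau_r^{-1-2\delta}n(r)\dd r .
\end{equation}
Thus $n(t)\lesssim\sqrt p\,\tau^\alpha$, and the drift in \eqref{eq:free} is moderate. So, uniformly in $T$, the variable $\|Y_\infty\|_{\VV^{-\beta}}$ has Gaussian tails, while $\Psi^T$ has all moments and $\Psi^T\ge-C|\Lambda|$.

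\textbf{Step 2.} Let $T<\infty$. By It\^o's formula and (a), with $g_t,h_t$ evaluated at $\rho_T*W_t$,
\[
e^{-U_S(\rho_T*W_S)}=\exp\Big(-\int_0^S\langle g_t,\dd X_t\rangle-\frac12\int_0^S\|g_t\|^2_{L^2}\dd t\Big)\exp\Big(-\int_0^S\!\!\int_\Lambda h_t\Big).
\]
Since $g_t$ has linear growth, Novikov's criterion applies on short intervals, and the first factor is a martingale. Girsanov's theorem gives, for bounded continuous $A$,
\[
\E\big[A(W_S)e^{-U_S(\rho_T*W_S)}\big]=\E\Big[A(Y_S)\exp\Big(-\int_0^S\!\!\int_\Lambda h_t(\rho_T*Y_t)\Big)\Big].
\]
By (a) and (b), both exponentials stay bounded as $S\to\infty$. Hence
\begin{equation}\label{eq:girsanov}
\int A(\phi)e^{-V_T(\rho_T*\phi)}\vartheta_L(\dd\phi)=\E\big[A(Y^T_\infty)e^{-\Psi^T}\big].
\end{equation}
This is an identity between finite measures, so it holds for all measurable $A\ge0$.

\textbf{Step 3.} By (c), (d) and Gronwall's lemma, $\EE|Y^T_t-Y^\infty_t|^2\to0$ for each $t$ as $T\to\infty$. With (d) and Lemma~\ref{lem:moderate} this gives $\Psi^T\to\Psi^\infty$ in $L^1(\mathbb P)$. It also gives $Y^T_\infty\to Y^\infty_\infty$ in probability, first as distributions and then in $\VV^{-\beta}$, by the uniform bound in $\VV^{-\gamma}$. Step 1 provides uniform integrability. So \eqref{eq:girsanov} converges for $A=e^{-|\Lambda|f}$ and for bounded continuous $A$.

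\textbf{Step 4.} For $T\le\infty$, apply Theorem~\ref{th:BD} to $\Psi=|\Lambda|f(Y^T_\infty)+\Psi^T$. Replacing $X$ by $X+\int_0^\cdot l$ in \eqref{eq:free} produces the field $\phi$ of the control $u=l-g(\rho_T*\phi)$. By uniqueness for this equation, every control of finite cost arises in this way. This is \eqref{eq:torus}. The last claim follows from the entropy bound and Pinsker's inequality.
\end{proof}

\section{Gamma convergence}\label{sec:gamma}

In this section $(T_j,L_j)\to(\infty,\infty)$, infinite values being allowed, and $\cC_j=\cC_{T_j,L_j}$. We begin with compactness and the liminf inequality.

\begin{lemma}\label{lem:liminf}
Let $u^j$ be stationary controls on $\Lambda_{L_j}$ with $\sup_j\cC_j(u^j)<\infty$. There are a subsequence and a stationary control $u$ on $\R^d$ such that $\mu_{u^j}\to\mu_u$ along it and $\cC(u)\le\liminf_j\cC_j(u^j)$.
\end{lemma}

\begin{proof}
We may assume that the costs converge. By \eqref{eq:gsplit} and \eqref{eq:coercive}, $\int_0^S\EE|u^j_t|^2\dd t$ is bounded for each $S$. So $(X^j,\int_0^\cdot u^j)$ is tight as a continuous path in a weighted Sobolev space of negative order. By stationarity and the smoothness of $J_t$, the fields $\phi^j$ are bounded in probability in $C^{1/4}([0,S];H^1(\langle x\rangle^{-d-1/2}\dd x))$. They are therefore tight in $C(\R_+;L^2(\varpi))$. The variables $\phi^j_\infty$ are tight in $\XX$. By Skorokhod's theorem we may assume that all these objects converge almost surely along a subsequence.

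By Fatou's lemma the limit of $\int_0^\cdot u^j$ has the form $\int_0^\cdot u$, with $\int_0^S\EE u_t^2\dd t<\infty$. Translation invariance, and the independence of the increments of $X^j$ from the past of $(X^j,\int_0^\cdot u^j)$, pass to the limit. Since $L_j\to\infty$, the limit $X$ is a cylindrical Brownian motion on $L^2(\R^d)$. Thus $(X,u)$ is a stationary control.

After an integration by parts in time, $\phi=W+I(u)$ is a continuous linear relation between tempered distributions. Hence $\phi^j$ converges to the field $\phi$ of $u$. By (d), $h_t^{T_j,L_j}(\rho_{T_j}*\phi^j_t)\to h_t(\phi_t)$ in $L^1(\varpi)$, and $l^j\to l$ as distributions in $(t,x)$. Fatou's lemma, applied to $h_t+C\lambda\tau^{-2}\ge0$ and to the weighted $L^2$ norm of $l^j$, gives the inequality for the cost. Finally \eqref{eq:terminal}, which is uniform in $j$, identifies $\lim_j\phi^j_\infty$ with $\phi_\infty$.
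\end{proof}

To construct recovery sequences we need a criterion for the convergence of costs. The couplings below need not be stationary or respect the filtrations.

\begin{lemma}\label{lem:cont}
Let $u^j$ and $u$ be stationary controls of finite cost on $\Lambda_{L_j}$ and on $\R^d$. Let $w^j$ and $w$ be their reduced drifts, for $T=T_j$ and $T=\infty$. Assume that the $(Z^j)^4$ are uniformly integrable for $\EE$, and that for some coupling
\[
\|w^j-w\|_\cH\to0,\qquad\EE|W^j_t-W_t|^2\to0\quad\text{for all }t.
\]
Then $\cC_j(u^j)\to\cC(u)$ and $\mu_{u^j}\to\mu_u$.
\end{lemma}

\begin{proof}
Apply Gronwall's lemma to \eqref{eq:ode}, using (c) and (d). It shows that $\EE|\phi^j_t-\phi_t|^2\to0$, boundedly on bounded time intervals. By (b), $\|h_t(\varphi)\|_{L^1(\varpi)}\lesssim_S1+\|\varphi\|^2_{L^2(\varpi)}$ for $t\le S$. So (d) and uniform integrability give the convergence of the cost accumulated on $[0,S]$. By \eqref{eq:tail} and the hypotheses, the cost accumulated after $S$ tends to zero as $S\to\infty$, uniformly in $j$. The terminal laws are tight, and $\phi^j_\infty(\theta)\to\phi_\infty(\theta)$ in probability for $\theta\in C_c^\infty$, by \eqref{eq:terminal}.
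\end{proof}

Call a control \emph{bounded} if $|w_t(x)|\le A\tau^{-\sigma-1/2}$ for a deterministic constant $A$. Then $|Z|\lesssim A$.

\begin{lemma}\label{lem:approx}
Let $u$ be a stationary control of finite cost on $\R^d$. There are bounded Brownian controls $u^j$ on $\R^d$ with $\cC(u^j)\to\cC(u)$ and $\mu_{u^j}\to\mu_u$.
\end{lemma}

\begin{proof}
We modify $w$ several times. Each time Lemma~\ref{lem:cont} applies with $T_j=L_j=\infty$, and a diagonal argument concludes.

\textbf{Step 1.} Replace $w_t$ by $\E[w_t|\cF_S]$. This replaces $Z$ by $\E[Z|\cF_S]$. As $S\to\infty$ the drifts converge in $\cH$, and the fields $Z$ converge in $L^4(\mathbb P\otimes\varpi)$ by martingale convergence. So we may assume that $w$ and $Z$ are $\cF_S$-measurable for some $S$.

\textbf{Step 2.} Truncating $w$ could destroy the $L^4$ bound on $Z$, so we repair the terminal value after time $S$. Let $w^n$ be $w\mathbf 1_{t\le n}$ truncated at height $n$, and let $Z^n$ be $Z$ truncated at height $n$. The field $D^n=Z^n-I_\infty(w^n)$ is bounded and $\cF_S$-measurable, and $\EE|D^n|^2\to0$. Take a Schwartz mollifier $\varrho$ with $\hat\varrho$ compactly supported. The function $\int_S^\infty\hat J_t^2\dd t$ is smooth, and it is positive because $\eta$ is analytic. So $\hat k=\hat\varrho/\int_S^\infty\hat J_t^2\dd t$ defines a Schwartz function $k$. Set
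\[
\tilde w^n_t=\varrho*w^n_t+\mathbf 1_{t>S}\,J_t*k*D^n .
\]
This is the reduced drift of a bounded stationary control, and $I_\infty(\tilde w^n)=\varrho*Z^n$. As $n\to\infty$ we have $\tilde w^n\to\varrho*w$ in $\cH$ and $\varrho*Z^n\to\varrho*Z$ in $L^4$. Now let $\varrho$ tend to the Dirac mass. Thus we may assume that $u$ is bounded.

On each interval of a fine finite time grid, replace $w$ by its average over the preceding interval. So we may also assume that $w=\sum_{i=1}^nw^{(i)}\mathbf 1_{(t_i,t_{i+1}]}$, with $t_1>0$ and with $w^{(i)}$ bounded and $\cF_{t_i}$-measurable.

\textbf{Step 3.} Let $j>2/t_1$, $B=[0,j)^d$ and $X'=(X_t-X_{2/j})_{t\ge2/j}$. The increments of $X$ after $t_i$ are independent of $\cF_{t_i}$. Sampling successively from conditional laws, we obtain measurable maps $\Phi_i$ with the following property. If $\upsilon_1,\dots,\upsilon_n$ are independent standard normal variables, independent of $X'$, then $X'|_B$ and the fields
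\[
\Phi_i(X'|_{B\times[2/j,t_i]},\upsilon_1,\dots,\upsilon_i),\qquad i\le n,
\]
have the same joint law as $X'|_B$ and the fields $w^{(i)}|_B$.

Take a new cylindrical Brownian motion $X^j$. Lind's Rokhlin lemma \cite{Lind} states that a free measure preserving action of $\R^d$ on a standard probability space admits a set whose translates by the points of $B$ are disjoint and fill measure at least $1-1/j$. Apply it to the white noise $X^j_{1/j}$. We obtain a family of disjoint translates of $B$ which is an equivariant function of $X^j_{1/j}$ and covers the origin with probability at least $1-1/j$. In each of these cubes, produce $\upsilon_1,\dots,\upsilon_n$ by testing $X^j_{2/j}-X^j_{1/j}$ against the translates of $n$ fixed orthonormal functions on $B$. Define $w^j$ in that cube by the maps $\Phi_i$, and put $w^j=0$ outside the cubes. The resulting controls are Brownian and uniformly bounded.

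Condition on the cubes, and let $B_0$ be the one containing the origin, if there is one. By stationarity of $(X,w)$, we can couple so that $(X,w)$ is independent of the cubes, and so that on $B_0$ we have $w^j=w$ and the two noises have the same increments after time $2/j$. The position of the origin in $B_0$ is uniform, so $B_0$ contains any given ball with probability tending to one. The hypotheses of Lemma~\ref{lem:cont} follow by dominated convergence.
\end{proof}

\begin{lemma}\label{lem:limsup}
Let $L_j<\infty$, let $u$ be a bounded Brownian control on $\R^d$ and let $f$ be an observable. Then
\[
\limsup_j\cW_{T_j,L_j}(f\circ\cE_{L_j})\le f(\mu_u)+\cC(u).
\]
\end{lemma}

\begin{proof}
Let $z_j$ be uniform in $[0,L_j)^d$ and independent of $X$. Let $(X^j,w^j)$ be the periodic extension of the restriction of $(X,w)$ to $[0,L_j)^d-z_j$. Through \eqref{eq:ode} it defines a stationary control $u^j$ on $\Lambda_{L_j}$, bounded uniformly in $j$. The cube contains any given ball with probability tending to one. So Lemma~\ref{lem:cont} gives $\cC_j(u^j)\to\cC(u)$ and $\mu_{u^j}\to\mu_u$.

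The random measures $\cE_{L_j}(\phi^j_\infty)$ have means $\mu_{u^j}$. Hence their laws are tight, and each limit is a law on $\cP$ with barycenter $\mu_u$. As a factor of white noise, $\mu_u$ is ergodic. Therefore $\cE_{L_j}(\phi^j_\infty)\to\mu_u$ in probability, and $\E f(\cE_{L_j}(\phi^j_\infty))\to f(\mu_u)$. The claim follows from \eqref{eq:torus}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(i) and (ii)]
By \eqref{eq:Fsmall} and Lemma~\ref{lem:liminf} with $T_j=L_j=\infty$, the minimum in (i) is attained. By Lemma~\ref{lem:approx} it equals the infimum over bounded Brownian controls. Lemma~\ref{lem:limsup} then bounds $\limsup_j\cW_{T_j,L_j}(f\circ\cE_{L_j})$ by this minimum.

For the lower bound, first let $G=0$. Choose $u^j$ within $1/j$ of the infimum in \eqref{eq:torus}, and make it stationary by a random translation. Its value is $\int F\dd\mu_{u^j}+\cC_j(u^j)$, and its cost is bounded by \eqref{eq:Fsmall}. Lemma~\ref{lem:liminf} gives the lower bound, which proves (i) for $G=0$.

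For $f=0$, Proposition~\ref{prop:torus} lets us also require that $\mu_{u^j}$ be within $1/j$ in total variation of the translation invariant measure $\nu_{T_j,L_j}$. This identifies the limit points as in (ii). Since $\cW_{T,L}(0)\le C$ by \eqref{eq:coercive} with $w=0$, the same approximation shows that the whole family $(\nu_{T,L})$ is tight.

Now let $G$ be general. Put $\cI_F(\mu)=\cI(\mu)+\int F\dd\mu$ where $\cI$ is finite, and $\cI_F=\infty$ at all other finite signed measures. This function is convex, because two controls can be mixed by an $\cF_0$-measurable coin. Its sublevel sets are compact by Lemma~\ref{lem:liminf}. The case $G=0$ and the Fenchel--Moreau theorem give
\begin{equation}\label{eq:dual}
\cI_F(\mu)=\sup_{F'\in C_b(\XX)}\Big\{\cW(F+F')-\int F'\dd\mu\Big\}.
\end{equation}
Consider the laws of $\cE_{L_j}$ under the probability measures proportional to $e^{-|\Lambda|\int F\dd\cE_{L_j}}\nu_{T_j,L_j}$. Let $\Theta(\phi)=\|\theta\phi\|_{\VV^{-\gamma}}$, with $\alpha<\gamma<\beta$ and $\theta=1$ near $[0,1]^d$. The sets $\{\mu\in\cP:\int\Theta\dd\mu\le A\}$ are compact. By \eqref{eq:torus} and \eqref{eq:Fsmall}, with $\gamma$ in place of $\beta$, the free energies of $F-\Theta$ are bounded below. By Chebyshev's inequality our laws are exponentially tight.

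An exponentially tight sequence satisfies the large deviation upper bound with the Legendre transform of its limiting logarithmic moment generating function \cite[Theorem 4.5.3 and Lemma 1.2.18]{DZ}. By \eqref{eq:dual} this transform is $\cI_F-\cW(F)$. The upper bound in Varadhan's lemma \cite[Lemma 4.3.6]{DZ} now gives $\liminf_j\cW_{T_j,L_j}(f\circ\cE_{L_j})\ge\inf(G+\cI_F)$, as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ldp}]
Theorem~\ref{th:main}(i) with $F=0$ is a Laplace principle whose rate function has compact sublevel sets. This implies the large deviation principle \cite[Theorem 1.2.3]{DE}. The two formulas are (i) and \eqref{eq:dual}, and rotation invariance follows from Proposition~\ref{prop:key}(e). It remains to prove concavity.

Let $\mu_u=a\mu_1+(1-a)\mu_2$, with $0<a<1$ and $\mu_1,\mu_2\in\cP$. The variables $D_k=(\dd\mu_k/\dd\mu_u)(\phi_\infty)$ are bounded and translation invariant. Let $A$ be bounded and $\cF_t$-measurable. Let $\Xi$ be $\exp(i(X_{t'}-X_t)(\theta))$ minus its mean, where $t'>t$ and $\theta\in C_c^\infty$. Distant translates of $A\Xi$ are orthogonal in $L^2(\mathbb P)$, as one sees by conditioning on $\cF_t$. They all have the same scalar product with $D_k$, so $\E[D_kA\Xi]=0$. Thus $X$ remains an $(\cF_t)$-Brownian motion under $D_k\mathbb P$. We obtain two stationary controls with terminal laws $\mu_1,\mu_2$ whose costs average to $\cC(u)$. Hence $\cC(u)\ge a\cI(\mu_1)+(1-a)\cI(\mu_2)$.
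\end{proof}

\begin{remark}
The interaction survives both limits. Let $F(\phi)=\phi(\theta)$ with $\int\theta=1$. Then $\int F\dd\mu_u=\EE Z+O(1)$, and the reduced drift $w_t=a\hat J_t(0)$ has $Z=a$ and $\|w\|_\cH=|a|$. So \eqref{eq:coercive} gives $-\cW(rF)\asymp|r|^{4/3}$ for large $|r|$, whereas a Gaussian free energy is quadratic in $r$.
\end{remark}

\section{Small coupling}\label{sec:small}

We prove Theorem~\ref{th:main}(iii). Let $F$ be a bounded continuous function of finitely many variables $\phi(\theta)$, $\theta\in C_c^\infty$. If $u$ minimizes $\cC$, then $\cW(rF)\le\cW(0)+r\int F\dd\mu_u$ for all real $r$. So it suffices to show that $r\mapsto\cW(rF)$ is differentiable at $0$, for $\lambda$ below a threshold independent of $F$. We take $\bar\lambda=1$, $T=\infty$ and $L\in t_0^{-1}\mathbb N$, where $t_0\le1/2$ will be chosen small.

\textbf{Step 1} (Long range part). The field $W_\infty-W_{t_0}$ has covariance $\langle\xi\rangle^{-2s}(1-\Gamma(\langle\xi\rangle/t_0))$, where $\Gamma(z)=\int_z^\infty r^{2s-1}\eta(r)^2\dd r$. Its law is proportional to $e^{-\langle\phi,A*\phi\rangle/2}\vartheta_L$, with
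\[
\hat A(\xi)=\langle\xi\rangle^{2s}\frac{\Gamma}{1-\Gamma}(\langle\xi\rangle/t_0)\ge0 .
\]
Let $Y$ solve \eqref{eq:free} started from $0$ at time $t_0$. Steps 1--3 of Proposition~\ref{prop:torus} apply on $[t_0,\infty)$. They show that $\nu_{\infty,L}$ is the law of $Y_\infty$ under the probability measure proportional to
\begin{equation}\label{eq:tilt}
\exp\Big(\tfrac12\langle Y_\infty,A*Y_\infty\rangle-\int_{t_0}^\infty\!\!\int_\Lambda h_t(Y_t)\Big)\mathbb P .
\end{equation}
For complex $\xi$ with $|\operatorname{Im}\xi|\le t_0$, the number $\langle\xi\rangle=(1+\xi\cdot\xi)^{1/2}$ has real part at least $\langle\operatorname{Re}\xi\rangle/2$ and imaginary part of size at most $t_0$. By the Paley--Wiener theorem, $\Gamma$ decays faster than any power in $\{\operatorname{Re}z\ge1,\ |\operatorname{Im}z|\le1\}$. Shifting the contour of the Fourier integral gives, for small $t_0$ and all $k,n$,
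\begin{equation}\label{eq:A}
|\nabla^kA(x)|\le C_{k,n}\,t_0^n\,e^{-t_0|x|}.
\end{equation}

\textbf{Step 2} (Finite range). We replace $Y$ by a Picard iterate $\phi$. Put $t_j=2^jt_0$ and $\phi_{t_0}=0$. On $[t_j,t_{j+1}]$ define
\[
\phi^{[0]}_t=\phi_{t_j}+W_t-W_{t_j},\qquad\phi_t^{[i+1]}=\phi^{[0]}_t-\int_{t_j}^tJ_rg_r(\phi_r^{[i]})\dd r,\qquad\phi=\phi^{[N+1]} .
\]
The largest of the $L^p$ norms of these iterates satisfies \eqref{eq:gronwall}. So the drift $u=-g(\phi^{[N]})$ is moderate, and the bounds of Lemma~\ref{lem:moderate}(i) hold for $\phi$, uniformly in $t_0$ and $\lambda$. Each iteration gains a factor $C\tau^{-2\delta}$ in the difference of successive iterates. Therefore $l=g(\phi^{[N+1]})-g(\phi^{[N]})$ satisfies
\begin{equation}\label{eq:l}
\|l_t(x)\|_p\lesssim\lambda\sqrt p\,\tau^{2\alpha-1/2-2\delta N}\le\lambda\sqrt p\,\tau^{-2}.
\end{equation}
Novikov's criterion then holds on each interval of a suitable finite partition of $[t_0,\infty]$. By Girsanov's theorem we may replace $Y$ by $\phi$ in \eqref{eq:tilt}, if we also insert the stochastic exponential of $-\int\langle l,\dd X\rangle$.

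Divide $\Lambda$ into cubes $B_z$ of side $1/t_0$, indexed by a discrete torus. Let $\theta_z$ be the convolution of $\mathbf 1_{B_z}$ with a fixed compactly supported mollifier. We obtain
\[
\int e^{-r|\Lambda|\int F\dd\cE_L}\,\dd\nu_{\infty,L}=\frac{\mathcal Z(r)}{\mathcal Z(0)},\qquad\mathcal Z(r)=\E\prod_be^{\Psi_b},
\]
where $b$ runs over three kinds of bonds:
\begin{gather*}
\Psi_{zz'}=\tfrac12\langle\theta_z\phi_\infty,A*(\theta_{z'}\phi_\infty)\rangle,\qquad\Psi_{z*}=-r\int_{B_z}F(\phi_\infty(\cdot+x))\dd x,\\
\Psi_z=-\int_{t_0}^\infty\!\!\int_{B_z}\big(h_t(\phi_t)+\tfrac12l_t^2\big)-\int_{t_0}^\infty\langle\mathbf 1_{B_z}l_t,\dd X_t\rangle .
\end{gather*}
By Proposition~\ref{prop:key}(e), the values of $\phi_t$, $l_t$ and $h_t(\phi_t)$ at $x$ depend only on the noise within distance $\sum_jC/t_j=2C/t_0$ of $x$. So $\Psi_b$ depends on the noise in a set $S_b$ of cubes. For $b=z$ and $b=zz'$, these cubes lie within a bounded number of steps of $z$ or $z'$, and the bound does not depend on $t_0$.

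\textbf{Step 3} (Expansion). Let $p_z=p_0$, $p_{zz'}=p_0(1+|z-z'|)^{d+1}$ and $p_{z*}=\infty$. We can fix $p_0$, independently of $t_0$, so that $\sum_{b:\,y\in S_b}1/p_b\le1$ for every cube $y$. Put $\epsilon_b=\|e^{\Psi_b}-1\|_{p_b}$.

By \eqref{eq:A} with $n=2d+1$ and Lemma~\ref{lem:moderate}(i), summed over unit cubes, $\|\Psi_{zz'}\|_p\lesssim p\,t_0e^{-|z-z'|/2}$ for all $p$. Expanding the exponential gives $\epsilon_{zz'}\lesssim p_{zz'}t_0e^{-|z-z'|/2}$ for small $t_0$. For fixed $t_0$, Lemma~\ref{lem:moderate}(i) and \eqref{eq:l} give $\|\Psi_z\|_{2p_0}\lesssim\lambda$. Moreover $\|e^{\Psi_z}\|_{2p_0}$ is bounded for small $\lambda$. Indeed $h_t\ge-C\lambda\tau^{-2}$, and the stochastic integral $\mathcal N$ satisfies $\E e^{a\mathcal N}\le(\E e^{2a^2\langle\mathcal N\rangle})^{1/2}$, with $\|\langle\mathcal N\rangle\|_p\lesssim\lambda^2p$. Hence $\epsilon_z\lesssim\lambda$. Finally $\epsilon_{z*}\lesssim|r|$ for complex $|r|\le1$. Choosing first $t_0$, then $\lambda$, and then $r_0=r_0(F)$ small, we get
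\begin{equation}\label{eq:small}
\sum_{b:\,y\in S_b}\epsilon_be^{2|S_b|}\le1\qquad\text{for all $y$, all $L$ and $|r|\le r_0$.}
\end{equation}

Expand $\prod_b(1+(e^{\Psi_b}-1))$, and call a set of bonds a polymer if it is connected by overlaps of the sets $S_b$. By independence, $\mathcal Z(r)$ is the partition function of polymers $\mathfrak p$ with disjoint supports and activities $\E\prod_{b\in\mathfrak p}(e^{\Psi_b}-1)$. By our choice of the $p_b$, Finner's H\"older inequality for product measures \cite{Fin} bounds this activity by $\prod_{b\in\mathfrak p}\epsilon_b$.

Let $\mathfrak s_n$ be the supremum over $y$ of the sum of $\prod_{b\in\mathfrak p}\epsilon_be^{|S_b|}$ over polymers which have at most $n$ bonds and whose support contains $y$. Remove from such a polymer a bond $b$ with $y\in S_b$. What remains are polymers with disjoint supports, each meeting $S_b$. So
\[
\mathfrak s_{n+1}\le\sup_y\sum_{b:\,y\in S_b}\epsilon_be^{|S_b|}(1+\mathfrak s_n)^{|S_b|},
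\]
and \eqref{eq:small} gives $\mathfrak s_n\le1$ by induction. This implies the Koteck\'y--Preiss condition \cite{KP} with weight $\sum_{b\in\mathfrak p}|S_b|$. Therefore $\mathcal Z(r)\ne0$ for $|r|\le r_0$.

The functions $|\Lambda|^{-1}\log(\mathcal Z(r)/\mathcal Z(0))$ are thus holomorphic in this disc. They vanish at $0$ and have real part at most $r_0\|F\|_\infty$, so they form a normal family. For real $r$ they converge to $\cW(0)-\cW(rF)$, which is therefore analytic near $0$. \qed

\section{Perturbative estimates}\label{sec:pert}

A kernel with $n\ge2$ legs is a symmetric, translation invariant signed measure $P$ on $(\R^d)^n$. We let $\|P\|_t$ be its total variation with $x_1$ held fixed, weighted by $(1+\tau\operatorname{diam}\{x_1,\dots,x_n\})^m$. It defines the polynomial $\int_{\Lambda\times(\R^d)^{n-1}}\psi^{\otimes n}\dd P$ of a periodic field $\psi$. The gradient $\nabla P(\psi)(x)$ and the Hessian $\nabla^2P(\psi)(x,\dd x')$ make sense for every bounded $\psi$ on $\R^d$. A kernel without legs is a number, and its polynomial is that number times $|\Lambda|$. Kernels with two legs are even convolution kernels, and for these we also allow distributions.

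We look for kernels $P_t^{k,n}$, with $1\le k\le N$ and $n$ even, $0\le n\le2k+2$, such that $P^{1,4}_t$ is the kernel of $\int\psi^4$ and
\begin{equation}\label{eq:flow}
\dot P_t^{k,n}=-\binom{n+2}2\langle\Sigma_t,P_t^{k,n+2}\rangle+\frac12\sum_{\substack{k_1+k_2=k\\n_1+n_2=n+2}}n_1n_2\operatorname{Sym}\big(P_t^{k_1,n_1}\,\Sigma_t\,P_t^{k_2,n_2}\big).
\end{equation}
In the first term $\Sigma_t$ joins two legs of one kernel. In the second it joins one leg of each kernel. These equations do not involve $L$. Let
\[
D(k,n)=d-n\alpha-4k\delta .
\]
Since $\delta$ is irrational, $D$ vanishes only at $(1,4)$. It is negative at all other pairs with $n\ge4$, and $D(k,2)\le2\alpha<2$.

\begin{lemma}\label{lem:flow}
For $T\in[1,\infty]$ there is a solution of \eqref{eq:flow} with
\begin{equation}\label{eq:P}
\|\dot P^{k,n}_t\|_t\lesssim\tau^{D(k,n)-1}(1\wedge T/\tau)^m\quad(n\ge0),\qquad\|P^{k,n}_t\|_t\lesssim\tau^{D(k,n)}\quad(n\ge4).
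\end{equation}
Its two-leg kernels are $P^{k,2}_t=p^k_t\Id-\int_t^\infty Q^k_r\dd r$, where $|p^k_t|\lesssim\tau^{D(k,2)}$, $\|Q^k_t\|_t\le2\|\dot P_t^{k,2}\|_t$, and
\begin{equation}\label{eq:Q}
\|Q^k_r*J^T_t\|_t\lesssim\tau_t^{2-\sigma-1/2}\,\tau_r^{D(k,2)-3}\,(1\wedge T/\tau_t)^m,\qquad r\ge t .
\end{equation}
As $T\to\infty$, the quantities $p^k_t$, $Q^k_t$, $P^{k,2}_t*J^T_t$ and $P^{k,n}_t$, $n\ge4$, converge in these norms to their values at $T=\infty$. For $T=\infty$ the kernels are rotation invariant and supported on configurations of diameter at most $2k/t$.
\end{lemma}

\begin{proof}
We use induction, upwards in $k$ and, for fixed $k$, downwards in $n$. The right hand side of \eqref{eq:flow} is then already known. Integrating \eqref{eq:Q} gives
\begin{equation}\label{eq:PJ}
\|P^{k,2}_t*J^T_t\|_t\lesssim\tau^{D(k,2)-\sigma-1/2}(1\wedge T/\tau)^m .
\end{equation}
In \eqref{eq:flow} each two-leg kernel can be paired with one of the two factors of $\Sigma_t=J^T_t*J^T_t$. So it counts as a measure of norm $\tau^{D(k,2)}$. We bound $\Sigma_t$ in the supremum norm in the first term, and in $\|\cdot\|_t$ in the second. Since
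\[
D(k,n+2)+2\alpha=D(k,n)=D(k_1,n_1)+D(k_2,n_2)-2\sigma,
\]
Lemma~\ref{lem:J} gives the first bound in \eqref{eq:P}.

For $n\ge4$ and $k\ge2$ set $P_t^{k,n}=-\int_t^\infty\dot P_r^{k,n}\dd r$. As $D(k,n)<0$ and $\|\cdot\|_t\le\|\cdot\|_r$, the second bound follows. For $n=0$ set $P^{k,0}_t=\int_0^t\dot P_r^{k,0}\dd r$.

For $n=2$, let $\dot p^k_t$ be the total mass of $\dot P_t^{k,2}$, and let $Q^k_t=\dot P_t^{k,2}-\dot p^k_t\Id$. Integrate $\dot p^k$ with $p_0^k=0$ if $D(k,2)>0$, and with $p^k_\infty=0$ if $D(k,2)<0$. In both cases $|p_t^k|\lesssim\tau^{D(k,2)}$. The measure $Q^k_r$ is even and has mass zero, so
\[
Q^k_r*J^T_t=\frac12\int\big[J^T_t(\cdot+y)+J^T_t(\cdot-y)-2J^T_t\big]Q^k_r(\dd y).
\]
By \eqref{eq:J}, the norm $\|\cdot\|_t$ of the bracket is at most $C\tau_t^{-\sigma-1/2}(1\wedge T/\tau_t)^m$ times
\[
(1\wedge\tau_t|y|)^2(1+\tau_t|y|)^m\lesssim(\tau_t/\tau_r)^2(1+\tau_r|y|)^m .
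\]
This proves \eqref{eq:Q}. The same computation shows that $\int_t^\infty Q^k_r\dd r$ converges when tested against $C_b^2$.

The convergence as $T\to\infty$ follows along the induction by dominated convergence, since $J^T_t\to J_t$ in the Schwartz space. The last two properties follow along the induction as well, because the nonlocal parts are integrated only over $r\ge t$.
\end{proof}

For $T<\infty$ the limits $p_\infty^k$ and $P^{k,0}_\infty$ exist by \eqref{eq:P}, since $D(k,n)<m$. We define the renormalization constants by
\[
a_T=-\sum_{k\le N}\lambda^{k-1}p^k_\infty,\qquad b_T=-\sum_{k\le N}\lambda^{k-1}P^{k,0}_\infty .
\]

\begin{remark}\label{rem:mass}
Let $k_0$ be the largest $k$ with $D(k,2)>0$. The condition $p^{k_0}_0=0$ can be replaced by $p_0^{k_0}=a$ for any real $a$, with constants that depend on $a$. This changes $a_T$ by exactly $-\lambda^{k_0-1}a$. So every finite renormalization of the mass is covered.
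\end{remark}

Let $P^k_t$ be the polynomial with kernels $(P^{k,n}_t)_n$, and let $P_t=\sum_{k\le N}\lambda^kP^k_t$. By \eqref{eq:flow}, $\mathsf H_t[P](\psi)=\int_\Lambda h^{(0)}$, where
\[
h^{(0)}(x)=\frac12\int(\Sigma^L_t-\Sigma_t)(x-x')\nabla^2P_t(x,\dd x')-\frac12\sum_{k,k'\le N<k+k'}\lambda^{k+k'}(J^T_t\nabla P^k_t)(x)\,(J^T_t\nabla P_t^{k'})(x).
\]
The two-leg part of the first term is the constant $\sum_k\lambda^k\sum_{z\ne0}(P^{k,2}_t*\Sigma_t)(Lz)$. The first term is absent when $L=\infty$.

\begin{lemma}\label{lem:rem}
If $|\psi|\lesssim\tau^{d/4}$, then $|J^T_t\nabla P_t(\psi)|\lesssim\lambda\tau^{3d/4-\sigma-1/2}$ and $|h^{(0)}|\lesssim\lambda\tau^{-2}$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq:count}
D(k,n)+nd/4=d-(4k-n)\delta,\qquad4k-n\ge2(k-1).
\end{equation}
So \eqref{eq:P} and \eqref{eq:PJ} give $|J^T_t\nabla P^k_t|\lesssim\tau^{3d/4-\sigma-1/2-2\delta(k-1)}$. This proves the first claim, and it bounds the sum in $h^{(0)}$ by $C\lambda\tau^{d-1-2\delta N}\le C\lambda\tau^{-2}$. Next,
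\[
|(\Sigma_t^L-\Sigma_t)(x)|\lesssim\tau^{2\alpha-1}\sum_{z\neq0}(1+\tau|x+Lz|)^{-m}\lesssim\tau^{2\alpha-1}(\tau L)^{-m}(1+\tau|x|)^m .
\]
Hence the first term of $h^{(0)}$ is at most $C\lambda\tau^{2\alpha-1+d/2}(\tau L)^{-m}\le C\lambda\tau^{-2}L^{-m}$. For its two-leg part we use $\|P^{k,2}_t*\Sigma_t\|_{t,\infty}\le\|P^{k,2}_t*J^T_t\|_t\|J^T_t\|_{t,\infty}$.
\end{proof}

\section{Large field estimates}\label{sec:large}

We prove Proposition~\ref{prop:key}. Besides $\varepsilon$ we use a large time $t_*$, with $\tau_*=1+t_*$. The constant $C_0$ depends on neither of them, while implicit constants may depend on both. We often drop the index $t$, and we write $J$ for $J^T_t$.

\textbf{Step 1} (The potential). We separate the part of $P_t$ whose kernel need not be a measure:
\[
P_t(\psi)=\lambda\int_\Lambda\psi^4+\tfrac12\langle\psi,K_t\psi\rangle+R_t(\psi),\qquad K_t=-2\sum_{k\le N}\lambda^k\int_{t\vee t_*}^\infty Q^k_r\dd r .
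\]
Since $d\le4$, we have $\tau^2(\tau\vee\tau_*)^{2\alpha-2}\le\tau^{d/2}\tau_*^{-2\delta}$. So Lemma~\ref{lem:flow} gives
\begin{equation}\label{eq:K}
\|JK\|_t\le C_0\lambda\tau_*^{-2\delta}\tau^{\alpha-1/2},\qquad\|\dot K\|_t\le C_0\lambda(\tau\vee\tau_*)^{-2\delta}\tau^{d/2-1}.
\end{equation}
The kernels of $R$ are measures, and they all have $4k-n\ge2$. By \eqref{eq:count}, for $|\psi|\lesssim\tau^{d/4}$,
\begin{equation}\label{eq:R}
|\nabla R(\psi)|\lesssim\lambda\tau^{3d/4-2\delta},\qquad|\nabla^2R(\psi)|(x,x+\dd x')\lesssim\lambda\tau^{d/2-2\delta}\pi_t(\dd x').
\end{equation}
Here and below, $\pi_t$ is the normalized sum of $\Id$ and of the finitely many deterministic measures that occur, each divided by the power of $\tau$ which bounds its norm.

For a field $\varphi$ put $y=\varphi/M$, $\psi=M\chi(y)$ and $\bar\varphi=\varphi-\psi$. We define
\begin{align}
U_t(\varphi)&=\lambda M^4\int_\Lambda q(y)+\tfrac12\langle\varphi,K\varphi\rangle+R(\psi),\notag\\
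g_t(\varphi)&=JK\varphi+J\big[\lambda M^3q'(y)+\chi'(y)\nabla R(\psi)\big].\label{eq:g}
\end{align}
Then $U_0(0)=0$, $g_t=J\nabla U_t$ and $g_t(0)=0$. Since $q''$ is bounded, \eqref{eq:K} and \eqref{eq:R} give (c).

\textbf{Step 2} (The error). From now on $\nabla P$, $\nabla R$ and $\nabla^2R$ are evaluated at $\psi$, and $q$, $\chi$ and their derivatives at $y$. We have $\nabla U(\varphi)=\nabla P+K\bar\varphi+e$, where
\[
e=e_1+e_2,\qquad e_1=\lambda M^3(q'-4\chi^3),\qquad e_2=(\chi'-1)\nabla R .
\]
The chain rule and \eqref{eq:gain} give
\[
\mathsf H_t[U](\varphi)=\mathsf H_t[P](\psi)+\int_\Lambda\big(h^++h^{(1)}+\tilde h^{(2)}\big),
\]
where
\begin{align*}
h^+&=\tfrac d4\lambda\tau^{-1}M^4\omega(y),\\
h^{(1)}&=\bar\varphi\,\dot K\psi+\dot M(\chi-y\chi')\nabla R+\tfrac12\Sigma^L(0)\big[M^{-1}\chi''\nabla R+\lambda M^2(q''-12\chi^2)\big]\\
&\quad+\tfrac12(\chi'-1)\int\Sigma^L(x-x')\big(\chi'(y(x'))+1\big)\nabla^2R(x,\dd x')-\bar\varphi\,(JK)(J\nabla P)-e\,J(J\nabla P),\\
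\tilde h^{(2)}&=\tfrac12\bar\varphi\,\dot K\bar\varphi-\tfrac12(JK\bar\varphi+Je)^2 .
\end{align*}
In the term with $\nabla^2R$ we used its symmetry in $x$ and $x'$.

The quadratic term $\tilde h^{(2)}(x)$ also sees large fields at points other than $x$. We move this contribution to those points by adding terms of zero integral. Let
\[
\mathfrak m_1=|JK|_1\,|JK|+\tfrac14\big(|\dot K|+|\dot K|_1\Id\big),\qquad\mathfrak m_2=|J|_1\,|J| .
\]
By the Cauchy--Schwarz inequality, $|\tilde h^{(2)}|\le\mathfrak m_1*\bar\varphi^2+\mathfrak m_2*e^2$. We set
\begin{gather}
h^{(2)}=\tilde h^{(2)}+\big(\mathfrak m_1*\bar\varphi^2-|\mathfrak m_1|_1\bar\varphi^2\big)+\big(\mathfrak m_2*e^2-|\mathfrak m_2|_1e^2\big),\notag\\
h_t(\varphi)=h^++h^{(0)}+h^{(1)}+h^{(2)} .\label{eq:h}
\end{gather}
Then $\mathsf H_t[U]=\int_\Lambda h_t$, and
\begin{equation}\label{eq:h2}
-|\mathfrak m_1|_1\bar\varphi^2-|\mathfrak m_2|_1e^2\le h^{(2)}\le2\mathfrak m_1*\bar\varphi^2+2\mathfrak m_2*e^2 .
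\end{equation}
Formulas \eqref{eq:g} and \eqref{eq:h} make sense for all $T,L\le\infty$ and $\varphi\in L^2(\varpi)$.

\textbf{Step 3} (Positivity). Let $\zeta(y)=\min(y^{2N+2},|y|)$. The six functions
\[
y-\chi,\qquad\chi'-1,\qquad\chi'',\qquad\chi-y\chi',\qquad q'-4\chi^3,\qquad q''-12\chi^2
\]
are bounded in absolute value by $C_0\zeta$. Moreover $\zeta^2\le C_0\omega$ and $\zeta\le C_0\omega^{(N+1)/(N+2)}$.

Each term of $h^{(1)}$ is one of these six functions of $y(x)$ times a factor which is bounded uniformly in the field. We estimate these factors by Lemmas~\ref{lem:J} and~\ref{lem:rem}, \eqref{eq:K} and \eqref{eq:R}. Using $2\alpha=d/2-2\delta$ and $2\sigma=d/2+2\delta$, we find
\[
|h^{(1)}|\lesssim\lambda\tau^{d-1-2\delta}\zeta(y).
\]
Next, $\|\mathfrak m_1\|_t\le C_0\lambda\tau_*^{-2\delta}\tau^{d/2-1}$ and $\|\mathfrak m_2\|_t\le C_0\tau^{-d/2-1}$. Since $M^2=\varepsilon^2\tau^{d/2}$ and $\chi'$ is bounded, it follows that
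\[
|\mathfrak m_1|_1\bar\varphi^2\le C_0\varepsilon^{-2}\tau_*^{-2\delta}h^+,\qquad
2|\mathfrak m_2|_1e_1^2\le C_0\varepsilon^2h^+,\qquad
2|\mathfrak m_2|_1e_2^2\lesssim\lambda\tau^{d-1-2\delta}\zeta(y).
\]
Choose $\varepsilon$ with $C_0\varepsilon^2\le1/4$, and then $t_*$ with $C_0\varepsilon^{-2}\tau_*^{-2\delta}\le1/4$. By \eqref{eq:h2} and Lemma~\ref{lem:rem},
\[
h_t(\varphi)\ge\tfrac12h^+-C\lambda\tau^{d-1-2\delta}\zeta(y)-C\lambda\tau^{-2}.
\]
For every $c>0$, Young's inequality gives
\[
\tau^{-2\delta}\zeta\le c\,\omega+C_c\tau^{-2\delta(N+2)}\le c\,\omega+C_c\tau^{-d-1}.
\]
Taking $c$ small proves the lower bound in (b). The upper bound follows from the same estimates and the right hand side of \eqref{eq:h2}.

The constant $C_0$ was allowed to depend on $\rho$, and so were $\varepsilon$ and $t_*$. This dependence can be removed. Fix $\varepsilon$ and $t_*$ with the constant $C_0$ for $T=\infty$, increased by a fixed factor as explained now, and for finite $T$ replace $\varepsilon$ in the formulas above by the same value. The two inequalities for $\bar\varphi^2$ and $e_1^2$ then hold with the factor $1/4$ for $t\ge t_1(\rho)$ and all $T$, since their left hand sides carry a spare factor $\tau^{-2\delta}$: we have $\|JK\|_t^2\lesssim\tau^{d/2-1-2\delta}$, $\|\dot K\|_t\lesssim\tau^{d/2-1-2\delta}$ and $\|\mathfrak m_2\|_t\lesssim\tau^{-d/2-1-2\delta}$. On $[0,t_1(\rho)]$ the kernels $J$, $JK$ and $\dot K$ converge uniformly as $T\to\infty$, by the proof of Lemma~\ref{lem:flow}. So if $C_0$ is taken twice as large as needed for $T=\infty$, the inequalities hold for all $t$ once $T\ge T_0(\rho)$. For $T<T_0(\rho)$ we keep the values of $\varepsilon$ and $t_*$ that depend on $\rho$. Since only two pairs of values occur, all estimates remain uniform in $T$.

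\textbf{Step 4} (Remaining properties). Let $T,L<\infty$ and $t\ge t_*$. Integrating the first bound of \eqref{eq:P} over $[t,\infty)$ and using \eqref{eq:count}, we get
\[
|K_t|_1\le C_T\tau^{-1},\qquad\Big|R_t(\psi)+\lambda\int_\Lambda(a_T\psi^2+b_T)\Big|\le C_{T,L}\tau^{-1}.
\]
Hence $U_t\to V_T$ uniformly on bounded sets. Since $|\psi|\le|\varphi|$ and $M^4q(y)\ge\frac12\min(\varphi^4,M^2\varphi^2)$, the functional $U_t$ is bounded below uniformly for large $t$. This completes (a).

In the situation of (d), the kernels in \eqref{eq:g} and \eqref{eq:h}, and their absolute values, converge in $\|\cdot\|_t$ by Lemma~\ref{lem:flow} and dominated convergence. The functions $\Sigma^{L_j}$ converge boundedly and pointwise. The fields $\psi_j$ are uniformly bounded and converge in $\varpi$-measure. Therefore so do $\nabla R$, $J\nabla P$, $h^{(0)}$ and the bounded factors in $h^{(1)}$. The fields $\bar\varphi_j$, $e_j$ and $q'(y_j)$ converge in $L^2(\varpi)$, and $\omega(y_j)$ converges in $L^1(\varpi)$. Inserting this in \eqref{eq:g} and \eqref{eq:h} gives (d). Finally, (e) follows from the same two formulas, the choice of $\varepsilon$ and $t_*$ in Step 3, and the last statement of Lemma~\ref{lem:flow}. \qed

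\end{document}
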